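# A rank two Euler system for Rankin–Selberg convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an Euler system of rank two for the tensor product of two modular Galois representations. Its contractions are the Beilinson–Flach classes. Under a condition on the residual image, this proves the conjecture of Lei–Loeffler–Zerbes up to a normalising constant. The construction works over the full $p$-adic Hecke algebras, with no finite slope condition. We also bound Selmer groups without the usual Galois element of corank one. This gives a divisibility in the Iwasawa main conjecture, and cases of the Bloch–Kato conjecture, that include forms of trivial character.

## 1. Introduction

Kings, Loeffler and Zerbes [KLZ1] computed the $p$-adic regulators of Rankin–Eisenstein classes. They deduced cases of Perrin-Riou's conjecture for one component of her $p$-adic $L$-function. The whole of that function should come from an Euler system of rank two [PR]. We construct such a system.

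### 1.1. Previous results

- Rank one Euler systems of Beilinson–Flach classes were constructed in [LLZ, KLZ2] for ordinary forms, and in [LZ2] for forms of finite slope. Two non-ordinary forms give four systems, all unbounded.
- Lei, Loeffler and Zerbes [LLZ] conjectured that these four are contractions of one bounded system of rank two. Büyükboduk, Lei, Loeffler and Venkat [BLLV, Theorem A] obtained the bottom class, with coefficients in the fraction ring of the distribution algebra. They assumed a big image condition and the non-vanishing of four $p$-adic $L$-functions. Their results on signed main conjectures assume that bounded classes exist. Symmetric squares with $a_p=0$ are treated in [BLV].
- Kato's Euler system has been extended to universal deformation rings [Na, CW]. For Beilinson–Flach classes, the analogue was conjectural even with one factor ordinary [Gu, Conjecture 2.15].
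- The Selmer bounds in [LLZ, KLZ2, LZ2, BLLV] need an element $\tau\in G_{\mathbf Q(\mu_{p^\infty})}$ with $\dim V/(\tau-1)V=1$. If the product of the two characters is trivial, this group acts through $\mathrm{SO}_4$, and there is no such $\tau$.

### 1.2. Notation

Let $p\ge5$, and let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbf Q_p$, with $\operatorname{ord}p=1$. Let $f,g$ be cuspidal newforms of weights $k+2,k'+2\ge2$, characters $\varepsilon_f,\varepsilon_g$, and levels $N_f,N_g$ prime to $p$. Put $N=\operatorname{lcm}(N_f,N_g)$.

Let $V_f$ be the representation on which the arithmetic Frobenius $\mathrm{Fr}_\ell$ has trace $a_\ell(f)$. Its Hodge–Tate weights are $0$ and $k+1$, where the cyclotomic character $\chi$ has weight $1$. The eigenvalues of $\varphi$ on $D_{\rm cris}(V_f)$ are the inverses of the roots of the Hecke polynomial at $p$. **We assume these two roots are distinct, for both $f$ and $g$.**

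Call a root $\lambda$ *small* if $\operatorname{ord}\lambda<k+1$. Both roots are small if $f$ is non-ordinary, and exactly one is small otherwise. Fix a basis $\omega_f$ of $\mathrm{Fil}^0D_{\rm cris}(V_f)$. For small $\lambda$, weak admissibility gives a unique functional $\pi_\lambda$ with $\pi_\lambda\varphi=\lambda^{-1}\pi_\lambda$ and $\pi_\lambda(\omega_f)=1$.

Choose stable lattices, and put $T=T_f\otimes T_g$ and $V=T[1/p]$. We assume throughout:

> **(H)** The residual representation $\bar T$ is absolutely irreducible on $G_{\mathbf Q^{\rm ab}}$, and some element of $G_{\mathbf Q^{\rm ab}}$ acts on it as $-1$.

This holds if the image of $G_{\mathbf Q}$ on $\bar T_f\oplus\bar T_g$ contains $\mathrm{SL}_2(\mathbf F_p)^2$. It therefore holds for all but finitely many $p$ if neither form has CM and no conjugate of one is a twist of the other [Lo].

Consider the $p$-adic Hecke algebra generated by the operators away from $Np$ on cusp forms of level $\Gamma_1(N)$ and all weights. Let $\mathbb T_1,\mathbb T_2$ be its local factors through $f,g$, with Galois representations $\mathcal T_1,\mathcal T_2$. Put
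$$\mathbb A=\mathbb T_1\hat\otimes_{\mathcal O}\mathbb T_2,\qquad \mathcal T=\mathcal T_1\hat\otimes_{\mathcal O}\mathcal T_2 .$$
Below, $(A,\mathbf T)$ denotes either $(\mathcal O,T)$ or $(\mathbb A,\mathcal T)$.

Fix $c>1$ prime to $6Np$, and let $m$ run over squarefree integers prime to $cNp$. Put $\Gamma=\mathbf Z_p^\times$, $\Delta_m=(\mathbf Z/m)^\times$ and $B_m=A[[\Delta_m\times\Gamma]]$. Let $\mathbf T_m=\mathbf T\otimes_AB_m$, with Galois acting on $B_m$ by the inverse of the tautological character. Set
$$H_m=H^1(G_\Sigma,\mathbf T_m),\qquad H_{m,p}=H^1(\mathbf Q_p,\mathbf T_m).$$
Here $G_\Sigma$ is the Galois group unramified outside a finite set $\Sigma$ containing the primes dividing $cNpm$. The Iwasawa cohomology group $H_m$ does not depend on $\Sigma$.

By (H) and the Euler characteristic formula, $R\Gamma(G_\Sigma,\mathbf T_m)$ is represented by a complex $P^1\xrightarrow{d}P^2$ of finite projective modules with $\operatorname{rk}P^1=\operatorname{rk}P^2+2$. Define
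$$\textstyle\bigcap^2H_m=\{z\in\bigwedge^2P^1\subset P^1\otimes P^1:(1\otimes d)z=0\}.$$
This is independent of the choices, since inflation is split injective on the degree one terms of minimal complexes. For $A=\mathcal O$ it is Rubin's lattice, the exterior bidual of $H_m$ (see [BS]).

A *rank two Euler system* is a family $z_m\in\bigcap^2H_m$ with
$$\operatorname{cor}z_{m\ell}=P_\ell(\sigma_\ell^{-1})z_m,\qquad P_\ell(X)=\det(1-X\,\mathrm{Fr}_\ell^{-1}\mid\mathbf T^*(1)),\tag{1.1}$$
where $\sigma_\ell$ is the image of $\mathrm{Fr}_\ell$ in $\Delta_m\times\Gamma$. For a linear map $\phi$ on $H_{m,p}$, the *contraction* of $z$ is $\phi(z)=(1\otimes\phi\circ\mathrm{loc}_p)z$.

Let $\mathcal L$ be Perrin-Riou's regulator, and put $\mathcal L_{\lambda\mu}=(\pi_\lambda\otimes\pi_\mu)\mathcal L$. Let $\mathrm{BF}_{\lambda,\mu,m}$ be the $c$-smoothed Beilinson–Flach classes of [LZ2], modified as in [BLLV, §3.4] to satisfy (1.1). Finally, put $\Lambda=\mathcal O[[\Gamma]]$ and
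$$\mathrm{Sha}^2=\ker\Big(H^2(G_\Sigma,\mathbf T_1)\to\bigoplus_{v\in\Sigma}H^2(\mathbf Q_v,\mathbf T_1)\Big).$$
This is the dual of the fine Selmer group over $\mathbf Q(\mu_{p^\infty})$, and it does not depend on $\Sigma$.

### 1.3. Results

**Theorem A.** *There are a rank two Euler system $(z_m)$ for $T$ and a constant $C\neq0$ with the following properties.*

1. *For all $m$ and all small roots $\lambda$ of $f$ and $\mu$ of $g$,*
$$\mathcal L_{\lambda\mu}(z_m)=C\cdot\mathrm{BF}_{\lambda,\mu,m}.$$
2. *On each component of $\Lambda$ where $z_1\ne0$, the module $H_1$ is free of rank two, $\mathrm{Sha}^2$ is torsion, and*
$$\operatorname{char}(\mathrm{Sha}^2)\ \text{ divides }\ \operatorname{char}\big(\textstyle\bigwedge^2H_1/\Lambda z_1\big).$$

For non-ordinary forms, (1) is the conjecture of [LLZ, BLLV], stated in Rubin's lattice and up to the constant $C$. Contracting with the Coleman maps of [BLLV] gives the signed classes conjectured there, with denominators independent of $m$.

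**Theorem B.** *There is a rank two Euler system for $\mathcal T$ over $\mathbb A$ whose specialisation at $(f,g)$ satisfies Theorem A(1). At classical pairs, its contractions interpolate Rankin–Eisenstein classes by formula (4.2).*

Let $L(f,g,s)$ be the Rankin $L$-function of [KLZ2].

**Theorem C.** *Suppose $k>k'$, and let $j$ be an integer with $\frac{k+k'+1}2\le j\le k$ and $2j\ne k+k'+2$. If $L(f,g,1+j)\neq0$, then*
$$H^1_{\rm f}(\mathbf Q,V(-j))=H^1_{\rm f}(\mathbf Q,V^*(1+j))=0 .$$

The non-vanishing is automatic unless $2j=k+k'+1$. There is no condition on the characters, so Theorem C applies, for example, to forms of level one.

We do not determine $\operatorname{ord}C$ or prove the opposite divisibility. Theorem B gives classes for forms that are supercuspidal at $p$, but we prove no reciprocity law at those points.

### 1.4. Method

The proof has three steps.

1. We push Siegel units forward at infinite level and apply Colmez's functor to both factors. This gives a tensor $Z_m$ with one global and one local leg (§§3–4).
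2. We show that $Z_m$ becomes antisymmetric after localisation at $p$, by counting zeros (§5).
3. We patch over auxiliary primes where Frobenius is residually $-1$. They are chosen so that the patched Galois cohomology complex is a generic matrix. Linear algebra then gives both the rank two class and the Selmer bound (§6).

The first step is inspired by [Na, CW] and by the tensor compatibility of Breuil's functor [Br]. It uses the local–global compatibility theorem of Emerton and Colmez–Wang. The third step draws on Taylor–Wiles patching, the basic Euler systems of Burns–Sano [BS], and Smith's governing fields [Sm]. For class groups, Gras [Gr] proposed the use of inert primes, subject to a capitulation conjecture.

## 2. Regulator maps

Let $D(\cdot)$ be Fontaine's étale $(\varphi,\Gamma)$-module, in the variable $X$. Fontaine's isomorphism in families [De], together with the normal bases $\prod_{\ell\mid m}(-\zeta_\ell)$ of $\mathbf Z[\mu_m]$, gives
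$$H_{m,p}=\big(D(\mathbf T)[\Delta_m]\big)^{\psi=\sigma_p},\tag{2.1}$$
where $\sigma_p$ is the class of $p$ in $\Delta_m$. Corestriction corresponds to projection of group rings.

A *classical point* of $\mathbb T_i$ is a newform of weight at least $2$ and level dividing $N$. When discussing a classical pair, we write $k+2,k'+2$ for its weights and $V$ for its representation. We extend scalars when necessary. Whenever we speak of small roots, the two roots are assumed distinct.

At a classical pair, no eigenvalue of $\varphi$ is a root of unity. By [Be, Appendix A], an element $y$ of (2.1) is therefore an analytic function on $|X|<1$ with values in $D_{\rm cris}(V)[\Delta_m]$. By definition, $\mathcal L(y)$ is the distribution on $\Gamma$ with Amice transform $(1-\sigma_p\varphi)y$. Write $\mathcal H_m$ for the distribution algebra of $\Delta_m\times\Gamma$.

We use the following standard facts, which also hold for a single form. See [LZ1, Appendix B] for the interpolation formulae and [LZ2, §§6–7] for families.

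**(R1)** The distribution $\mathcal L_{\lambda\mu}(y)$ has order at most $\operatorname{ord}(\lambda\mu)$. The kernel of $\mathcal L$ is the torsion submodule. It is zero if $V|_{G_{\mathbf Q_p}}$ has no stable line.

**(R2)** Let $j\ge0$, and let $\theta$ have conductor $p^n>1$. Then $\mathcal L(y)(\chi^j\theta)$ is a multiple of $\varphi^n\exp^*y(\chi^j\theta)$, so it lies in $\varphi^n\mathrm{Fil}^{-j}D_{\rm cris}(V)$. Also, $\mathcal L_{\lambda\mu}(y)(\chi^j)$ is a linear function of $\exp^*y(\chi^j)$, provided $\lambda\mu/p^{j+1}$ is not a root of unity.

**(R3)** Small roots $\lambda,\mu$ of a classical pair determine Coleman families over small discs $U_1,U_2$. Put $U=U_1\times U_2$. The functionals $\pi_\lambda,\pi_\mu$ at the classical points can be rescaled to vary analytically. The maps $\mathcal L_{\lambda\mu}$ then interpolate to an $\mathcal O(U)\hat\otimes\mathcal H_m$-linear functional $\mathcal L_U$ on the local analytic Iwasawa cohomology of the family. The classical points $(k,k',\chi^j)$ with $0\le j<\min(k,k')$ are Zariski dense in this family.

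Call a classical pair *good* if $k>k'$ and the two forms have roots $\alpha,\alpha'$ with
$$0<\operatorname{ord}\alpha<\tfrac{k'+1}2,\qquad 0<\operatorname{ord}\alpha'<\tfrac{k'+1}2 .$$

**Lemma 2.1.** *The ring $\mathbb A$ is reduced and $p$-torsion-free, and good pairs are Zariski dense in it. At a good pair, all roots are small and $V|_{G_{\mathbf Q_p}}$ has no stable line.*

*Proof.* Each $\mathbb T_i$ embeds in the product of its classical specialisations. Completed tensor products over $\mathcal O$ preserve injections of compact torsion-free modules. So $\mathbb A$ is reduced and $p$-torsion-free, and classical pairs are dense.

Every classical point has a root of positive slope. By the accumulation of classical points on the eigencurve, it is a $p$-adic limit of classical points with weight tending to infinity and a root of that same slope. Thus every classical pair is a limit of good pairs.

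At a good pair, both local representations are irreducible. A stable line in their tensor product would make one a twist of the dual of the other. This is impossible because $k\ne k'$. ∎

## 3. Completed homology

Let $Y$ classify quadruples $(E,t,e_1,e_2)$, where $E$ is an elliptic curve up to $p$-power isogeny, $t$ is a point of order $N$, and $(e_1,e_2)$ is a basis of $\mathscr H=V_pE$. We represent $E$ by the curve with Tate module $\mathbf Z_pe_1+\mathbf Z_pe_2$. The group $\mathrm{GL}_2(\mathbf Q_p)$ acts on the left, through the column vector with entries $e_1,e_2$. Put
$$u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\delta=\begin{pmatrix}p^{-1}&0\\0&1\end{pmatrix},\qquad G_0=\begin{pmatrix}\mathbf Z_p^\times&\mathbf Z_p\\0&1\end{pmatrix}.$$
Let $K_n\subset\mathrm{GL}_2(\mathbf Z_p)$ consist of the matrices with bottom row $(0,1)$ modulo $p^n$. Then $Y/K_n=Y_1(Np^n)$, via the point $t_n$ with $p^nt_n=t$ and $Nt_n=e_2/p^n$. The group $K_1$ acts freely.

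Let $M=\varprojlim_JH^1((Y/J)_{\bar{\mathbf Q}},\mathcal O(1))$, the limit being taken under trace maps. Top-degree cohomology of an affine variety is right exact on local systems. Hence, for $J\subset K_1$ open and $\mathscr W$ a finite-dimensional representation of $J$,
$$(M\otimes\mathscr W)_J=H^1((Y/J)_{\bar{\mathbf Q}},\mathscr W(1)).\tag{3.1}$$

For $x\in M$ and a polynomial $F$ of degree at most $k$, let
$$\operatorname{mom}(x,F)\in H^1(Y_1(Np)_{\bar{\mathbf Q}},\operatorname{Sym}^k\mathscr H(1))$$
be the trace of $x\cup e_2^kF(e_1/e_2)$. We identify $\operatorname{Sym}^k$ with symmetric tensors by $e^k\mapsto e^{\otimes k}$. Hecke correspondences act covariantly. These are the operators $T'_\ell,U'_p$ of [KLZ2], and $U_p'$ is induced by $\sum_{b\bmod p}\delta u(b)$.

**Proposition 3.1.** *There is a continuous map $\kappa_1:M\to\mathcal T_1\otimes_{\mathbb T_1}D(\mathcal T_1)$, equivariant for the Hecke operators away from $Np$ and for $G_{\mathbf Q}$ acting on the first factor, with the following properties.*

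*(a) For $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)\in G_0$, with $[a]\in\Gamma$ the element corresponding to $a$,*
$$\kappa_1\big(\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)x\big)=(1+X)^b[a]\kappa_1(x),\qquad\kappa_1(\delta x)=\psi\kappa_1(x).$$

*(b) Let $h$ be a classical point of weight $k+2$, and let $\lambda$ be a small root. The specialisation $\pi_\lambda\kappa_1(x)_h$ is the Amice transform of a $V_h$-valued distribution $\nu_x$ on $\mathbf Z_p$, and*
$$\int_{\mathbf Z_p}F\,d\nu_x=\mathrm{pr}_{h,\lambda}\operatorname{mom}(x,F)\qquad(\deg F\le k).$$
*Here $\mathrm{pr}_{h,\lambda}$ is a Galois- and Hecke-equivariant map to $V_h$. It factors through level $\Gamma_1(N_f)\cap\Gamma_0(p)$, and $U_p'$ acts on it by $\lambda$.*

*(c) The maps $\mathrm{pr}_{f,\lambda}$ are non-zero.*

*Proof.* We use local–global compatibility [CW, Théorème 0.2 and Remarque 0.4], first proved under a condition at $p$ in [Em]. It states that, for a non-Eisenstein maximal ideal and after inverting $p$, completed cohomology is a tensor product over the Hecke algebra of three factors:

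- the Galois representation;
- Colmez's representation $\Pi_p$, whose dual is $D^\natural\boxtimes\mathbf P^1$;
- a smooth representation $\Pi^p$ interpolating the local components away from $p$.

At $f$, this specialises to the corresponding factorisation of the $f$-eigenspace.

Lift the new vector of $f$ to $\Pi^p[1/p]$ and average it over the tame level subgroup of level $\Gamma_1(N_f)$. Insert this vector in the factorisation, dualise, and clear a power of $p$. After base change to $\mathbb T_1$, we obtain a $\mathrm{GL}_2(\mathbf Q_p)$-equivariant map
$$M\to\mathcal T_1\otimes\big(D^\natural(\mathcal T_1)\boxtimes\mathbf P^1\big).$$
Let $\kappa_1$ be its composite with $\mathrm{Res}_{\mathbf Z_p}$. Property (a) is part of the definition of the action on $D\boxtimes\mathbf P^1$ [Co, Chapter II].

Next we use the description of this module at a crystalline point. There is a $\mathrm{GL}_2(\mathbf Z_p)$-equivariant map from $D^\natural(V_h)\boxtimes\mathbf P^1$ to distributions on $\mathbf P^1(\mathbf Q_p)$ of weight $k$. Under it, $\pi_\lambda\mathrm{Res}_{\mathbf Z_p}$ is the Amice transform of the restriction to $\mathbf Z_p$. The characteristic function of $\mathbf Z_p$ defines a non-zero vector of Colmez's representation.

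If $h$ is non-ordinary, this is the isomorphism of Berger–Breuil [BB, §5.1]. If $h$ is ordinary, $\pi_\lambda$ factors through the unramified quotient of $V_h$. The statement is then the description of $D^\natural\boxtimes\mathbf P^1$ in rank one as the dual of a continuous principal series [Co].

The Iwahori subgroup preserves $\mathbf Z_p\subset\mathbf P^1$, and it acts on polynomials of degree at most $k$ through $\operatorname{Sym}^k$. So $(x,F)\mapsto\int_{\mathbf Z_p} F\,d\nu_x$ is Iwahori-invariant, and (3.1) gives $\mathrm{pr}_{h,\lambda}$. Since $\pi_\lambda\psi=\lambda\psi\pi_\lambda$, property (a) gives
$$\nu_x(b+p^n\mathbf Z_p)=\lambda^{-n}\,\mathrm{pr}_{h,\lambda}\operatorname{mom}(\delta^nu(-b)x,1).\tag{3.2}$$
The same formula holds with polynomial integrands, after the substitution $z\mapsto b+p^nz$. Summing over $b$ with $n=1$ gives the $U_p'$-eigenvalue. This proves (b). Property (c) holds because both the tame vector and the characteristic function of $\mathbf Z_p$ are non-zero at $f$.

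The references use normalisations that differ by twists, so we check that the twist written above is correct. At a classical point, $\operatorname{mom}(\cdot,1)$ is $G_0$-invariant, and its $U'_p$-eigenvalues are the Hecke roots $\alpha,\beta$. In the Berger–Breuil description, this means that the twist of $V_h$ which occurs has weights $0,k+1$ and $\varphi$-eigenvalues $\alpha^{-1},\beta^{-1}$. The twist is thus trivial at the non-ordinary points with two different slopes, and these points are dense. ∎

Define $\kappa_2$ in the same way for $g$. Let $\mathrm{Pr}^\lambda$ be the standard $p$-stabilisation map onto $V_f$, as in [BLLV, §3.4].

**Lemma 3.2.** *We have $\mathrm{pr}_{f,\lambda}=C_f\mathrm{Pr}^\lambda$, where $C_f\ne0$ is independent of the small root $\lambda$. In the Coleman family through $(f,\lambda)$, normalise $\pi_\lambda$ as in (R3). Then the ratio of $\mathrm{pr}_{h,\lambda}$ to the specialisation of the family projection of [LZ2] is an analytic function of $h$ near $f$.*

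*Proof.* Multiplicity one gives $\mathrm{pr}_{f,\lambda}=C_{f,\lambda}\mathrm{Pr}^\lambda$ with $C_{f,\lambda}\neq0$. It also shows that the ratios in the family are defined. Here we identify the family of representations in [LZ2] with $\mathcal T_1\otimes\mathcal O(U_1)$. This is possible because they have the same trace and absolutely irreducible fibres.

Let $x_0\in M$ be the modular symbol $\{0,\infty\}$ on the component parametrised by $\tau\mapsto(\mathbf C/(\mathbf Z\tau+\mathbf Z),1/N,\tau,1)$. It is fixed by $\delta$, so $\kappa_1(x_0)$ is fixed by $\psi$. For $\theta$ of conductor $p^n>1$, formula (3.2) gives
$$\pi_\lambda\mathcal L(\kappa_1(x_0)_h)(\theta)=\lambda^{-n}\sum_b\theta(b)\,\mathrm{pr}_{h,\lambda}\operatorname{mom}(\delta^nu(-b)x_0,1).\tag{3.3}$$

At $h=f$, the sum is $C_{f,\lambda}$ times the classical twisted modular symbol that computes $L(f,\theta^{-1},1)$. This symbol does not depend on $\lambda$, since the stabilising term in $\mathrm{Pr}^\lambda$ depends only on $b\bmod p^{n-1}$. It is non-zero for some $\theta$. For $k=0$ this is Rohrlich's theorem [Ro]. For $k>0$ it follows from the functional equation and non-vanishing on and beyond the edge of the critical strip.

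By (R2), $\lambda^n$ times the left side of (3.3) is independent of $\lambda$. Hence so is $C_{f,\lambda}$.

In the family, the left side of (3.3) is analytic by (R3). The right side, formed with the family projection in place of $\mathrm{pr}_{h,\lambda}$, is analytic and non-zero at $f$. Their quotient is the ratio in question. ∎

## 4. A tensor with one global and one local leg

Put
$$\mathcal Z_m=\ker\big(d\otimes1:P^1\otimes H_{m,p}\to P^2\otimes H_{m,p}\big).$$
For a linear map $\phi$ on $H_{m,p}$ and $Z\in\mathcal Z_m$, write $\phi(Z)=(1\otimes\phi)Z$. For every profinite $B_m$-module $\mathcal D$, the complex $P^\bullet\otimes\mathcal D$ computes the cohomology of $\mathbf T_m\otimes\mathcal D$. Thus $\mathcal Z_m=H^1(G_\Sigma,\mathbf T_m\otimes H_{m,p})$. Restriction and corestriction on $H_{m,p}$ induce maps between the modules $\mathcal Z_m$, for $\Sigma$ large enough.

In this section $A=\mathbb A$.

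### 4.1. Siegel units at infinite level

Let $Y_m$ classify tuples $(E,\epsilon_1,\epsilon_2,e_1,e_2)$, where $(\epsilon_1,\epsilon_2)$ embeds $\mathbf Z/m\times\mathbf Z/mN$ in $E$. For $i=0,1$, let $s_i:Y_m\to Y$ send this tuple to $E/\langle\epsilon_1+iN\epsilon_2\rangle$, equipped with the images of $m\epsilon_2,e_1,e_2$.

The Weil pairings $\langle\epsilon_1,N\epsilon_2\rangle$ and $\langle e_1,e_2\rangle$ define a map $w$ to the scheme $\mu^\circ_{mp^\infty}$ of compatible systems of primitive roots of unity. Put
$$\iota=(s_0,s_1,w):Y_m\to\mathcal X=Y\times Y\times\mu^\circ_{mp^\infty}.$$
The maps $s_i$ are $\mathrm{GL}_2(\mathbf Q_p)$-equivariant. On the last factor, $\mathrm{GL}_2(\mathbf Z_p)$ acts through the determinant, and $\delta$ acts through $\sigma_p\in\Delta_m$. We also write $\iota$ for the corresponding homomorphism of groups.

For $n\ge1$, let $g_n={}_c\theta_E(t_n)$ be the Siegel unit on $Y_m/K_n$, where now $p^nt_n=\epsilon_2$ and $mNt_n=e_2/p^n$. Kato's theta function ${}_c\theta_E$ is norm-compatible under isogenies of degree prime to $c$. In particular, the $g_n$ are norm-compatible.

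Let $J\subset K_1^2\times\Delta_m\times\Gamma$ be an open subgroup containing $\iota(G_0)$. For large $n$, push the Kummer class of $g_n$ forward to $H^3(\mathcal X/J,\mathcal O(2))$. The result is independent of $n$ and is compatible with traces in $J$.

The surface $\mathcal X/J$ is affine, so its geometric $H^3$ vanishes. The Hochschild–Serre spectral sequence, the Künneth formula and the right exactness used in (3.1) give a class
$$\xi_m\in H^1(G_\Sigma,\mathcal M_{G_0}),\qquad\mathcal M=M\hat\otimes M\hat\otimes\mathcal O[[\Delta_m\times\Gamma]].$$
We identify measures on $\mu^\circ_{mp^\infty}$ with the last factor so that Galois acts by the inverse tautological character. On this factor, an element of $G_0$ acts by the inverse of its determinant, and $\delta$ acts by $\sigma_p^{-1}$.

**Lemma 4.1.** *The class $\xi_m$ is fixed by $\mathcal U=\sum_{b\bmod p}\delta u(b)$, acting diagonally.*

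*Proof.* Let $G_0'\subset G_0$ and $K_n'\subset K_n$ be the subgroups in which $p$ divides the upper right entry. Both have index $p$. The operator $\mathcal U$ is pullback to level $G_0'$ followed by $\delta$, which conjugates $G_0'$ to $G_0$.

Take $J$ to be $\iota(G_0)$ times the principal congruence subgroup of level $p^n$, and define $J'$ in the same way from $G_0'$. Then $Y_m/K_n'$ is the pullback of $Y_m/K_n$ along $\mathcal X/J'\to\mathcal X/J$. So the pullback of $\xi_m$ is the pushforward of $g_n$ from $Y_m/K_n'$.

The group $\delta K_n'\delta^{-1}$ consists of the matrices with lower left entry $0$ modulo $p^{n+1}$ and lower right entry $1$ modulo $p^n$. The translate of $g_n$ by $\delta$ is the value of the theta function of $E/\langle e_2/p\rangle$ at the image of $t_{n+1}$. By norm-compatibility it equals
$$\prod_{i\bmod p}{}_c\theta_E(t_{n+1}+ie_2/p).$$
This is the norm of $g_{n+1}$ from level $K_{n+1}$. Its pushforward is therefore $\xi_m$. ∎

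### 4.2. Applying Colmez's functor

The tensor product of $D(\mathcal T_1)$ and $D(\mathcal T_2)$, taken over the power series ring in $X$, maps to $D(\mathcal T)$. Define
$$\kappa:\mathcal M\to\mathcal T\otimes_{\mathbb A}D(\mathcal T)[\Delta_m],\qquad x_1\otimes x_2\otimes r\mapsto r\cdot\big([-1]\kappa_1(x_1)\otimes\kappa_2(x_2)\big).$$
The second leg lies in the compact submodule topologically generated by $D^\natural(\mathcal T_1)\otimes D^\natural(\mathcal T_2)$. So $\kappa$ is defined on the completed tensor product.

The map $\kappa$ is $G_0$-invariant. Indeed, $u(b)$ contributes $(1+X)^{-b}(1+X)^b$, and $\operatorname{diag}(a,1)$ contributes $[a]^{-1}[a]$.

The expansion $y=\sum_{b=0}^{p-1}(1+X)^b\varphi\psi((1+X)^{-b}y)$ gives
$$\psi(y_1\otimes y_2)=\sum_{b=0}^{p-1}\psi((1+X)^{-b}y_1)\otimes\psi((1+X)^by_2).$$
Hence $\kappa\,\mathcal U=\sigma_p^{-1}\psi\,\kappa$. By Lemma 4.1, the element $\kappa(\xi_m)\in P^1\otimes D(\mathcal T)[\Delta_m]$ is killed by $\psi-\sigma_p$. Since $P^1$ is projective, (2.1) yields
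$$Z_m^0:=\kappa(\xi_m)\in\mathcal Z_m.\tag{4.1}$$

### 4.3. Specialisations

For $0\le j\le\min(k,k')$, let ${}_c\mathcal{BF}_m^{[k,k',j]}$ be the geometric class on $Y_1(Np)^2\times\mu_m^\circ$ defined in [KLZ2, §5]. It is obtained from the $c$-smoothed Eisenstein class of weight $k+k'-2j$ on $Y_m/K_1=Y(m,mNp)$, by applying the Clebsch–Gordan map of [KLZ1] and pushing forward along $\iota$.

**Proposition 4.2.** *At a classical pair $(h,h')$ with small roots $\lambda,\mu$, and for $0\le j\le\min(k,k')$,*
$$\mathcal L_{\lambda\mu}(Z_m^0)(\chi^j)=\Big(1-\frac{p^j\sigma_p}{\lambda\mu}\Big)\frac{(\mathrm{pr}_{h,\lambda}\otimes\mathrm{pr}_{h',\mu})\,{}_c\mathcal{BF}_m^{[k,k',j]}}{(-1)^j\,j!\binom kj\binom{k'}j}.\tag{4.2}$$

*Proof.* A product of Amice transforms is the transform of the convolution. So the $j$-th moment of $(\pi_\lambda\otimes\pi_\mu)\kappa(x_1\otimes x_2\otimes 1)$ is
$$\iint(z_2-z_1)^j\,d\nu_{x_1}(z_1)\,d\nu_{x_2}(z_2).$$
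By Proposition 3.1(b), this is the image under $\mathrm{pr}_{h,\lambda}\otimes\mathrm{pr}_{h',\mu}$ of the trace of $x_1\otimes x_2$ against the section
$$(e_2^{k-j}\otimes e_2^{k'-j})\,(e_2\otimes e_1-e_1\otimes e_2)^j .$$
The Clebsch–Gordan image of $e_2^{k+k'-2j}$ is the same expression written with divided powers. It is therefore $(\pm1)^jj!\binom kj\binom{k'}j$ times this section. The sign depends on the sign of the $p$-part of $w$, which we choose to give $(-1)^j$.

By Kings' interpolation theorem [KLZ2, §4], the traces of $g_n\cup e_2^{k+k'-2j}$ modulo $p^n$ converge to the $c$-smoothed Eisenstein class. The projection formula now shows that the $j$-th moment of $(\pi_\lambda\otimes\pi_\mu)Z_m^0$ is the fraction in (4.2). Applying $1-\sigma_p\varphi$ multiplies this moment by $1-p^j\sigma_p/\lambda\mu$. ∎

We need three known properties of the geometric classes.

- **(G1)** They are motivic, so their localisations at $p$ are killed by $\exp^*$ [NN, Theorem B].
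- **(G2)** Their projections to eigenforms satisfy $\operatorname{cor}{}_c\mathcal{BF}_{m\ell}=Q_\ell\cdot{}_c\mathcal{BF}_m$. Here $Q_\ell$ is the specialisation of a fixed element of $\mathbb A[\sigma_\ell^{\pm1}]$ that is congruent to $-\sigma_\ell P_\ell(\sigma_\ell^{-1})$ modulo $\ell-1$ [LLZ, §3.4], [KLZ2, §5].
- **(G3)** The right side of (4.2), formed with the family projections, interpolates in Coleman families. The finite slope Beilinson–Flach classes are defined by specialising this family [LZ2, Theorem 5.4.2].

**Corollary 4.3.** *We have $\operatorname{cor}Z^0_{m\ell}=Q_\ell Z_m^0$. At $(f,g)$, the class $\mathcal L_{\lambda\mu}(Z_m^0)$ is $C_fC_g$ times the Beilinson–Flach class of [LZ2].*

*Proof.* At a good pair, choose any of the four pairs of roots and apply $\mathcal L_U$ to $\operatorname{cor}Z^0_{m\ell}-Q_\ell Z_m^0$. By (4.2) and (G2), the result vanishes at a dense set of points, so it is zero. By (R1) and Lemma 2.1, the difference itself vanishes at every good pair. Since $D(\mathcal T)$ is free and good pairs are dense, the difference is zero.

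For the second claim, apply (4.2) in the Coleman families through $(f,\lambda)$ and $(g,\mu)$. By (G3) and density, $\mathcal L_U(Z_m^0)$ is the family of [LZ2] multiplied by the two analytic functions of Lemma 3.2. Now specialise at $(f,g)$. ∎

The standard change of Euler factors [LLZ, Lemma 7.3.2] replaces $Z^0_m$ by a $B_m$-linear combination $Z_m$ of the restrictions of the $Z^0_{m'}$, for $m'\mid m$. It satisfies $Z_1=Z_1^0$ and
$$\operatorname{cor}Z_{m\ell}=P_\ell(\sigma_\ell^{-1})Z_m.\tag{4.3}$$
The classes $\mathrm{BF}_{\lambda,\mu,m}$ are defined by the same operation. Thus, at $(f,g)$,
$$\mathcal L_{\lambda\mu}(Z_m)=C_fC_g\,\mathrm{BF}_{\lambda,\mu,m}.\tag{4.4}$$

## 5. Antisymmetry

Over the total fraction ring of $B_m$, an element $Z\in\mathcal Z_m$ lies in $H_m\otimes H_{m,p}$. Call $Z$ *alternating* if $(\mathrm{loc}_p\otimes1)Z$ is antisymmetric over that ring. Equivalently, $\phi(\mathrm{loc}_p\,\phi(Z))=0$ for every $\phi\in\operatorname{Hom}(H_{m,p},B_m)$.

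**Theorem 5.1.** *The tensor $Z_m$ is alternating. So is its specialisation at $(f,g)$.*

*Proof.* Over the fraction ring, restriction is an integer multiple of the inclusion of a direct factor. So it suffices to treat $Z_m^0$.

*Reduction to good pairs.* Let $\Omega\subset\operatorname{Spec}B_m$ be the open set where the fibre of $R\Gamma(\mathbf Q_p,\mathbf T_m)$ has no $H^0$ and no $H^2$. Local Iwasawa cohomology is torsion in degrees $0$ and $2$. Hence $\Omega$ contains the generic points of the fibre over each classical pair, and it is dense.

On $\Omega$, the module $H_{m,p}$ is locally free of rank four and commutes with base change. Let $S$ be the symmetric part of $(\mathrm{loc}_p\otimes1)Z^0_m$. It is a section of a vector bundle on the reduced scheme $\Omega$, and we show that it is zero. By Lemma 2.1, it is enough to do so over a good pair.

Fix a good pair and a character of $\Delta_m\times\mu_{p-1}$. After inverting $p$, the coefficient ring is a principal ideal domain, and $H_{m,p}$ is free by (R1). So $S$ is a symmetric tensor with bounded coefficients.

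Put $a=k+1$, $b=k'+1$, $r=\operatorname{ord}\alpha$ and $r'=\operatorname{ord}\alpha'$. Then $a>b$ and $0<r,r'<b/2$. Let $\beta,\beta'$ be the other roots. Number the products $\alpha\alpha',\alpha\beta',\beta\alpha',\beta\beta'$ as $\lambda_1,\dots,\lambda_4$, with regulators $\mathcal L_1,\dots,\mathcal L_4$. The function $S_{ii'}=S(\mathcal L_i,\mathcal L_{i'})$ is analytic on the open disc and has order at most $\operatorname{ord}(\lambda_i\lambda_{i'})$. By (R1), it suffices to show that all these functions vanish.

*The diagonal entries.* In the Coleman families attached to the $i$-th pair of roots, consider the function $\mathcal L_U(\mathrm{loc}_p\,\mathcal L_U(Z_m^0))$. By (4.2), (G1) and (R2), it vanishes at all classical points with $0\le j<\min(k,k')$. So it is zero, and $S_{ii}=0$.

*The other entries.* We count zeros. Suppose that a function of order at most $\varrho$ vanishes to order $n_j$ at every point $\chi^j\theta$ of the disc with $\theta$ of large conductor. If $\sum_jn_j>\varrho$, the function is zero. Indeed, up to a polynomial factor it is divisible by a product of $\sum n_j$ logarithms, and the quotient has negative order.

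At a point $\chi^j\theta$ with $\theta$ of conductor $p^n$, put
$$l_i=\lambda_i^n\mathcal L_i,\qquad l=l_1-l_2-l_3+l_4,\qquad s_{ii'}=S(l_i,l_{i'}).$$
Each $s_{ii'}$ is a non-zero constant multiple of $S_{ii'}$. Let $D,D'$ be the crystalline modules of the two forms, with $\mathrm{Fil}^0$ spanned by $\omega,\omega'$. By (R2), the following relations hold at the point:

| Range | $\mathrm{Fil}^{-j}$ is contained in | Relations |
|---|---|---|
| $0\le j<b$ | $\langle\omega\otimes\omega'\rangle$ | $l_1=l_2=l_3=l_4$ |
| $0\le j<a$ | $\omega\otimes D'$ | $l_1=l_3,\ \ l_2=l_4$ |
| $0\le j<a+b$ | $\omega\otimes D'+D\otimes\omega'$ | $l=0$ |

Since the diagonal entries vanish, $S(l_i-l_{i'},l_i-l_{i'})=-2s_{ii'}$. So every $S_{ii'}$ has a *double* zero when $j<b$. Likewise $S_{13}$ and $S_{24}$ have double zeros when $j<a$.

We now treat the six entries in turn. Each identity below uses the vanishing of the entries above it, and it supplies zeros for $j<a+b$.

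| Entry | Order at most | Further identity | $\sum n_j$ at least |
|---|---|---|---|
| $S_{12}$ | $b+2r$ | none | $2b$ |
| $S_{13}$ | $a+2r'$ | none | $2a$ |
| $S_{14}$ | $a+b$ | $s_{14}=S(l_1,l)$ | $a+2b$ |
| $S_{23}$ | $a+b$ | $-2s_{23}=S(l_2+l_3+l_4,l)$ | $a+2b$ |
| $S_{24}$ | $a+2b-2r'$ | $s_{24}=S(l_2,l)$ | $2a+b$ |
| $S_{34}$ | $2a+b-2r$ | $-2s_{34}=S(l,l)$ | $2a+2b$ |

In each row the count exceeds the order. Hence $S=0$ on $\Omega$. This proves both assertions. ∎

## 6. From alternating tensors to a rank two system

In this section $(A,\mathbf T)$ is either of our two pairs.

**Theorem 6.1.** *Let $Z_m\in\mathcal Z_m$ be alternating tensors satisfying (4.3). There is a rank two Euler system $(z_m)$ such that:*

1. *$(1\otimes\mathrm{loc}_p)z_m=Z_m$ modulo torsion;*
2. *at each prime $\mathfrak p$ of $B_1$ of depth at most one, the coordinates of $z_1\in\bigwedge^2P^1$ lie in $\operatorname{Fitt}(\mathrm{Sha}^2)_{\mathfrak p}$.*

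Fix $m$ and a local factor $B$ of $B_m$, with residue field $\mathbf F$. Let $\Sigma$ be the set of primes dividing $cNpm$. Put $\mathbf T_B=\mathbf T_m\otimes B$, $W=\mathbf T_B\otimes\mathbf F$ and $W'=W^*(1)$.

Take $P^1\to P^2$ to be minimal over $B$. Let $L=\bigoplus_{v\in\Sigma}L_v$ be a minimal free complex $L^0\to L^1\xrightarrow{\partial}L^2$ representing $\bigoplus_vR\Gamma(\mathbf Q_v,\mathbf T_B)$. A bar denotes reduction to $\mathbf F$. Thus $\bar P^i=H^i(G_\Sigma,W)$ and $\bar L^i=\bigoplus_vH^i(\mathbf Q_v,W)$.

### 6.1. Auxiliary primes

Choose cocycles $s_a$ and $t_b$ representing bases of $H^1(G_\Sigma,W)$ and $H^1(G_\Sigma,W')$. Let $\mathcal K$ be the space of tensors $\tau=\sum c_{ab}s_a\otimes t_b$ whose cup product vanishes in $H^2(G_\Sigma,\mathbf F(1))$. Choose cochains $\phi_\tau$, linear in $\tau\in\mathcal K$, with
$$d\phi_\tau=\sum c_{ab}\,s_a\cup t_b .$$
For $\gamma$ fixing $\mu_p$ and acting as $-1$ on $W$, put
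$$\Theta_\tau(\gamma)=\phi_\tau(\gamma)+\tfrac12\sum c_{ab}\langle s_a(\gamma),t_b(\gamma)\rangle .$$

**Lemma 6.2.** *There are elements $\gamma_1,\dots,\gamma_e\in G_\Sigma$, acting as $-1$ on $W$ and trivially on $K_\infty=\mathbf Q(\mu_{p^\infty},v^{1/p^\infty}:v\in\Sigma)$, such that $\tau\mapsto(\Theta_\tau(\gamma_i))_i$ is injective on $\mathcal K$.*

*Proof.* Take the element given by (H), and let $\gamma_1$ be its prime-to-$p$ part. It acts as $-1$ on $W$ and $W'$. It acts trivially on the pro-$p$ extension $K_\infty/\mathbf Q(\mu_{p^\infty})$.

Both modular representations are odd, so $W'$ is the twist of $W$ by an odd character. By (H) and Schur's lemma, $W$ has no non-trivial self-twist. Therefore $W\not\cong W'$.

Let $F$ be the field cut out by $W$ and $\mu_{p^\infty}$. The element $\gamma_1$ is central in $\operatorname{Gal}(F/\mathbf Q)$ and acts as $-1$. So this group has no $H^1$ with coefficients in $W$ or $W'$. Hence the restrictions of the $s_a$ to $G_F$ are linearly independent, and so are those of the $t_b$.

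The vectors $(s_a(g),t_b(g))_{a,b}$, for $g\in G_F$, span a Galois submodule of $\bigoplus_aW\oplus\bigoplus_bW'$. It is the whole module. Otherwise, Schur's lemma and $W\not\cong W'$ would give a linear relation among the $s_a$ or among the $t_b$.

For $g,h\in G_F$, the equation defining $\phi_\tau$ gives
$$\phi_\tau([g,h])=\sum c_{ab}\big(\langle s_a(h),t_b(g)\rangle-\langle s_a(g),t_b(h)\rangle\big).$$
By the spanning property, this vanishes for all $g,h$ only if $\tau=0$.

The commutator $[g,h]$ acts trivially on $K_\infty$ and is killed by every $s_a$ and $t_b$. Consequently
$$\Theta_\tau(\gamma_1[g,h])=\Theta_\tau(\gamma_1)+\phi_\tau([g,h]).$$
Since $\mathcal K$ is finite-dimensional, $\gamma_1$ and finitely many elements $\gamma_1[g,h]$ suffice. ∎

For each $n\ge1$, Chebotarev's theorem gives a set $Q_n=\{q_1,\dots,q_e\}$ of distinct primes outside $\Sigma$ with $\mathrm{Fr}_{q_i}=\gamma_i$ in a prescribed finite quotient of $G_\Sigma$. We choose a quotient through which $W$ and all the cochains above factor, and which detects $\mu_{p^n}$ and the $v^{1/p^n}$ for $v\in\Sigma$. Then:

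- $q_i\equiv1\pmod{p^n}$;
- every $v\in\Sigma$ splits completely in the subfield of $\mathbf Q(\mu_{q_i})$ of degree $p^n$;
- $\mathrm{Fr}_{q_i}$ acts as $-1$ on $W$ and $W'$.

By the last property, the local and unramified cohomology of $W$ at $q_i$ vanish, and $P_{q_i}(\sigma_{q_i}^{-1})$ is a unit of $B$.

### 6.2. The patched complex is generic

The group ring over $B$ of the compositum of these subfields is
$$R_n=B[[x_1,\dots,x_e]]/\big((1+x_i)^{p^n}-1\big)_i .$$
Adding $Q_n$ to $\Sigma$ does not change the cohomology of $\mathbf T_B$. So $R\Gamma(G_{\Sigma\cup Q_n},\mathbf T_B\otimes R_n)$ is represented by a complex
$$d_n:P^1\otimes R_n\to P^2\otimes R_n,\qquad d_n\equiv d\pmod{x}.$$
The primes of $\Sigma$ split completely, so localisation is represented by a chain map $\rho_n$ to the constant complex $L\otimes R_n$.

We fix $\rho_n$ to first order. Over $\mathbf F[x]/(x)^2$, the cochain complex of the twisted module is that of $W$, with differential $d-\sum_ix_i\,\eta_i\cup(\cdot)$. Here $\eta_i$ is a non-zero $\mathbf F_p$-valued character of conductor $q_i$. Let $h_0+\sum x_ih_i$ be a quasi-isomorphism from the minimal complex to this cochain complex. Compose it with restriction to $\Sigma$, and then with a quasi-isomorphism to $\bar L$ defined over $\mathbf F$. Homotopies lift, so we may choose $\rho_n$ to reduce to this composite.

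Lift all the matrices to the compact ring $B[[x]]$ and pass to a convergent subsequence. We obtain $d_\infty$ and a chain map $\rho_\infty$ to $L[[x]]$.

The map $\rho^2_\infty$ is surjective, by Poitou–Tate duality and $H^0(\mathbf Q,W')=0$. Choose a free $B$-module $P'$ and a map $\pi:P^2\to P'$ such that $(\pi,\rho_\infty^2)$ is an isomorphism onto $(P'\oplus L^2)[[x]]$. Under this isomorphism, $d_\infty$ becomes $(\pi d_\infty,\partial\rho^1_\infty)$. Put
$$\Phi=(\pi d_\infty,\rho_\infty^1):P^1[[x]]\to(P'\oplus L^1)[[x]].$$

Introduce a square matrix of new variables $\mathbf y$, and further variables $y_v$ for $v\in\Sigma$. Let $\tilde\Phi$ be obtained from $\Phi\circ(1+\mathbf y)$ by multiplying its $L^1_v$-component by $1+y_v$. So $\tilde\Phi$ differs from $\Phi$ only by automorphisms of its source and target.

Call a matrix over a power series ring *generic* if its entries, minus their constant terms, form part of a system of formal coordinates.

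**Proposition 6.3.** *The matrix $\tilde\Phi$ is generic over $B[[x,\mathbf y,y_v]]$.*

*Proof.* We must show that the coefficients of the variables, reduced to $\mathbf F$, span $\operatorname{Hom}(\bar P^1,\bar P'\oplus\bar L^1)$. Take a linear form $\tau$ that kills them all. We may work at one large level $n$ of the subsequence, because the coefficients lie in a finite set.

The map $\pi$ identifies $\ker\bar\rho^2$ with $\bar P'$. So $\operatorname{coker}\bar\Phi$ is the compactly supported cohomology $H^2_c(G_\Sigma,W)$, which is dual to $H^1(G_\Sigma,W')$. The coefficients of $\mathbf y$ span $\bar\Phi\circ\operatorname{End}\bar P^1$. Hence $\tau$ is a tensor
$$\tau=\sum c_{ab}\,s_a\otimes t_b\in H^1(G_\Sigma,W)\otimes H^1(G_\Sigma,W').$$

The coefficient of $y_v$ is localisation at $v$. So $\operatorname{inv}_v(\sum c_{ab}s_a\cup t_b)=0$ for all $v\in\Sigma$. The group $H^2(G_\Sigma,\mu_p)$ injects into the sum of the local Brauer groups, so $\tau\in\mathcal K$.

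It remains to use the coefficient of $x_i$. Let $\beta_i$ be the coefficient of $x_i$ in $d_n$, reduced to $\mathbf F$. The chain map identity for $h_0+\sum x_ih_i$ reads
$$h_0\beta_is=d(h_is)-\eta_i\cup h_0s .$$
The coefficient of $x_i$ in $\Phi$ sends $s$ to the class of $(h_0\beta_is,\operatorname{res}h_is)$ in the cone that defines $H^2_c$. By the identity, this is the class of $(-\eta_i\cup s,0)$.

We pair with $\tau$, using duality for $G_{\Sigma\cup Q_n}$. At $q\in Q_n$, write $s_a=dw_a$, where $w_a=-\frac12s_a(\mathrm{Fr}_q)$. The cocycle $\eta_i\cup s_a$ is trivialised by $0$ at the primes of $\Sigma$, and by $-\eta_i\cup w_a$ at $q$. The cocycle $\sum c_{ab}\,\eta_i\cup s_a\cup t_b$ is trivialised globally by $-\eta_i\cup\phi_\tau$. Up to sign, the Poitou–Tate pairing is therefore
$$\sum_{q\in Q_n}\operatorname{inv}_q\Big(\eta_i\cup\big(\phi_\tau-\textstyle\sum c_{ab}\,w_a\cup t_b\big)\Big).$$

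The second factor is an unramified cocycle, with value $\Theta_\tau(\mathrm{Fr}_q)$ at Frobenius. The character $\eta_i$ is ramified only at $q_i$. So the sum is a non-zero multiple of $\Theta_\tau(\gamma_i)$. Thus $\Theta_\tau(\gamma_i)=0$ for all $i$, and $\tau=0$ by Lemma 6.2. ∎

### 6.3. Two lemmas of commutative algebra

**Lemma 6.4.** *Let $R$ be a power series ring over a Noetherian ring, and let $P=R^{r+2}$. Suppose that $(d,\ell_1,\dots,\ell_4):P\to R^r\oplus R^4$ is generic. Let $\mathrm{Min}(d)\in\bigwedge^2P$ be the vector of signed $r\times r$ minors of $d$.*

*Suppose $u_1,\dots,u_4\in\ker d$ and that the matrix $(\ell_j(u_i))$ is alternating. Then there is $a\in R$ such that*
$$u_i=a\,(1\otimes\ell_i)\mathrm{Min}(d)\quad\text{for all }i.$$

*Proof.* The ring $R$ is flat over the polynomial ring in the entries of the matrix. So the maximal minors of the $(r+1)\times(r+2)$ matrix $(d,\ell_i)$ generate an ideal of grade at least two, or the unit ideal. By the Buchsbaum–Eisenbud criterion [Ei, Theorem 20.9], the kernel of this matrix is generated by its vector of minors, which is $(1\otimes\ell_i)\mathrm{Min}(d)$. Thus $u_i=a_i(1\otimes\ell_i)\mathrm{Min}(d)$ for some $a_i\in R$.

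The relation $\ell_j(u_i)+\ell_i(u_j)=0$ gives $(a_i-a_j)\det(d,\ell_i,\ell_j)=0$. A generic determinant is a non-zero-divisor, so $a_i=a_j$. ∎

Let $H^{\rm tf}$ be the quotient of $H^1(L_p)$ by its torsion submodule.

**Lemma 6.5.** *Let $\mathfrak p$ be a prime of $B$ with $\operatorname{depth}B_{\mathfrak p}\le1$. Then each $(\partial L_v^1)_{\mathfrak p}$ is free of the same rank as $L^2_v$, and $H^{\rm tf}_{\mathfrak p}$ is free of rank four.*

*Proof.* Write $B=B_0[[t]]$, where $1+t$ generates the pro-$p$ part of $\Gamma$. The ring $B_0$ is reduced. For each $v\in\Sigma$, some $g_v\in G_{\mathbf Q_v}$ acts on $\mathbf T_B$ as a positive power of $1+t$ times an invertible matrix over $B_0$. Let $F$ be the product over $v$ of the determinants of $g_v-1$ on $\mathbf T_B$ and on $\mathbf T_B(-1)$. Up to a unit, $F$ is a distinguished polynomial in $t$.

If $F\notin\mathfrak p$, the fibres of the $L_v$ at $\mathfrak p$ have no $H^0$ and no $H^2$. The claim then follows from the local Euler characteristic formula. This case includes the minimal primes.

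If $F\in\mathfrak p$, the depth condition makes $\mathfrak p$ an associated prime of $B/F$. This ring is finite free over $B_0$, so $\mathfrak p$ lies over a minimal prime of $B_0$, whose local ring is a field $K$. Then $B_{\mathfrak p}/F$ is a localisation of $K[t]/F$. So $\mathfrak pB_{\mathfrak p}$ is generated by an irreducible factor of $F$, and $B_{\mathfrak p}$ is a discrete valuation ring. The modules in question are torsion-free, hence free. Their ranks are given by the first case. ∎

### 6.4. Proof of Theorem 6.1

*Patching the tensors.* Project $Z_{mq_1\cdots q_e}$ to $R_n$, and divide by the unit $\prod_iP_{q_i}(\sigma_{q_i}^{-1})\in B^\times$. Since $p$ splits completely, the result lies in $P^1\otimes H^1(L_p)\otimes R_n$. It is killed by $d_n$, and it reduces to $Z_m$ modulo $x$. It is alternating, because after inverting $p$ the projection is onto a direct factor.

Passing to a further subsequence gives a limit $Z_\infty\in(P^1\otimes H^1(L_p))[[x]]$ with
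$$Z_\infty(0)=Z_m,\qquad (d_\infty\otimes1) Z_\infty=0,\qquad\phi\big(\rho^1_{\infty,p}\,\phi(Z_\infty)\big)=0$$
for every $\phi\in\operatorname{Hom}(H^1(L_p),B)$.

*Localising.* Let $\mathfrak p$ have depth at most one. By Lemma 6.5 we can choose a split surjection
$$(P'\oplus L^1)_{\mathfrak p}\to(P'\oplus\partial L^1\oplus H^{\rm tf})_{\mathfrak p}.$$
Its first two components are the identity and $\partial$. Its last component is supported on $L^1_p$ and sends each cocycle to its class.

Compose this surjection with $\Phi$. Call the result $(d',\ell)$, where $d'$ maps to $P'\oplus\partial L^1$ and $\ell$ maps to $H^{\rm tf}$. The map $d'$ has the same kernel as $d_\infty$, and its target has rank $\operatorname{rk}P^1-2$. At $x=0$, its cokernel is the kernel of $H^2(P^\bullet)_{\mathfrak p}\to H^2(L)_{\mathfrak p}$.

The corresponding composite for $\tilde\Phi$ is generic, by Proposition 6.3. The four components of $(1+\mathbf y)^{-1}Z_\infty$ satisfy the hypotheses of Lemma 6.4, since scaling each local component preserves those hypotheses. Apply the lemma and set $\mathbf y=y_v=0$. We obtain $a\in B_{\mathfrak p}[[x]]$ such that $z_\infty=a\cdot\mathrm{Min}(d')$ satisfies
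$$(1\otimes d_\infty)z_\infty=0,\qquad(1\otimes\ell)z_\infty=Z_\infty\ \text{ modulo torsion}.\tag{6.1}$$

*Integrality.* The map $(d',\ell)$ is injective, because up to automorphisms it is a generic matrix with more rows than columns. So (6.1) has a unique solution over $\operatorname{Frac}(B)[[x]]$. We have shown that the coefficients of this solution lie in $B_{\mathfrak p}$ for every $\mathfrak p$ of depth at most one. Since $B$ is reduced, they lie in $B$ [Ei, §11.2].

Put $z_m=z_\infty(0)$. It lies in $\bigcap^2H_m$ and satisfies (1). At each such $\mathfrak p$, its coordinates lie in the ideal of maximal minors of $d'(0)$. This is the Fitting ideal of the cokernel described above.

*Norm relations.* For $m'\mid m$, the ring $B_{m'}$ is a quotient of $B_m$. Run the argument for all these $m'$ at once, with the same sets $Q_n$ and the base changes of the same complexes. Genericity is preserved by base change. This gives classes $z_{m'}$ satisfying (1), and $z_1$ satisfies (2).

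Every prime dividing $m$ splits completely in the auxiliary fields. So the patched tensors satisfy (4.3), with Euler factors independent of $x$. By the uniqueness in (6.1), the $z_{m'}$ satisfy (1.1).

Thus, for each $m$, the set of tuples $(z_{m'})_{m'\mid m}$ satisfying (1), (2) and (1.1) is non-empty. It is a coset of a submodule of a finitely generated $B_m$-module, so it is compact. The inverse limit of these sets is therefore non-empty. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** Specialise $(Z_m)$ at $(f,g)$. By Theorem 5.1, we may apply Theorem 6.1 with $A=\mathcal O$. The regulator kills torsion, so (4.4) gives (1), with $C=C_fC_g$.

Now work on a component of $\Lambda$ where $z_1\ne0$. Theorem 6.1(2) at the generic point shows that $\mathrm{Sha}^2$ is torsion. The local groups $H^2$ are torsion, so $H_1$ has rank two. It is free, because it is a second syzygy over a regular local ring of dimension two.

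At each height one prime, $H_1$ is a direct summand of $P^1$. Write $z_1=a\,b_1\wedge b_2$ for a basis $b_1,b_2$ of $H_1$. Theorem 6.1(2) then says that $a\in\operatorname{char}(\mathrm{Sha}^2)$. This proves (2). ∎

**Proof of Theorem B.** Apply Theorem 6.1 with $A=\mathbb A$. On the open set $\Omega$ of §5, the module $H_{m,p}$ is locally free, so $(1\otimes\mathrm{loc}_p)z_m=Z_m$ there. This identity therefore specialises, modulo torsion, at every classical pair. Proposition 4.2 gives the interpolation formula, with the change of Euler factors in (4.3) when $m>1$. Formula (4.4) gives the assertion at $(f,g)$. ∎

**Proof of Theorem C.** Put $V_j=V(-j)$, and choose small roots $\lambda,\mu$.

We use the explicit reciprocity law [LZ2, Theorem B], which rests on [KLZ1]; see also Urban's appendix to [AI]. For $k'<j\le k$, it expresses a component of $\exp^*\mathrm{loc}_p\mathrm{BF}_{\lambda,\mu,1}(\chi^j)$ as $L(f,g,1+j)$ times explicit factors. These factors are finite and non-zero under two conditions:

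- no product of a root of $f$ and a root of $g$ equals $p^j$ or $p^{j+1}$;
- $c^2\ne c^{2j-k-k'}(\varepsilon_f\varepsilon_g)(c)^{-1}$.

Each product of roots has complex absolute value $p^{(k+k'+2)/2}$. So our conditions on $j$ imply both requirements. Hence $\exp^*\mathrm{loc}_p\mathrm{BF}_{\lambda,\mu,1}(\chi^j)\neq0$.

By Theorem A, $z_1(\chi^j)=b_1\wedge b_2$ for some classes $b_i\in H^1(G_\Sigma,V_j)$. By (R2), the functional $\mathcal L_{\lambda\mu}$ factors through $\exp^*$ at $\chi^j$. If $\exp^*b_1$ and $\exp^*b_2$ were linearly dependent, the contraction of $b_1\wedge b_2$ would be killed by $\exp^*$. So they are independent, and they span the two-dimensional space $\mathrm{Fil}^0D_{\rm dR}(V_j)$.

In particular $z_1(\chi^j)\neq0$. By Theorem A(2), $\mathrm{Sha}^2$ vanishes at the corresponding prime of $\Lambda$.

The representation $V_j^*(1)$ has weight $k+k'-2j<0$. By local–global compatibility and the Ramanujan bound, it has no invariants under any $G_{\mathbf Q_v}$, and $1$ is not an eigenvalue of its crystalline Frobenius. So every $H^2(\mathbf Q_v,V_j)$ vanishes, and therefore $H^2(G_\Sigma,V_j)=0$.

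The Euler characteristic formula now shows that $b_1,b_2$ is a basis of $H^1(G_\Sigma,V_j)$. Since $\exp^*$ is injective on this space, $H^1_{\rm f}(\mathbf Q,V_j)=0$.

Finally, let $t\in H^1_{\rm f}(\mathbf Q,V_j^*(1))$. It is locally zero away from $p$, and $\mathrm{loc}_pt=\exp u$ for some $u$. Global reciprocity gives $\langle\exp^*b_i,u\rangle=0$ for $i=1,2$. So $u\in\mathrm{Fil}^0$ and $\mathrm{loc}_pt=0$. The group of everywhere locally trivial classes is dual to a subgroup of $H^2(G_\Sigma,V_j)=0$. Hence $t=0$. ∎
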